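\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\C{\mathbb{C}}\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}
\def\g{\mathfrak{g}}\def\h{\mathfrak{h}}\def\Ll{\mathfrak{l}}
\def\cW{\mathcal{W}}\def\cS{\mathcal{S}}\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}\def\cM{\mathcal{M}}\def\cE{\mathcal{E}}\def\cL{\mathcal{L}}
\def\bb{\mathbf{b}}\def\bl{\boldsymbol{\lambda}}\def\bmu{\boldsymbol{\mu}}
\def\bnu{\boldsymbol{\nu}}\def\one{\mathbf{1}}\def\UU{\mathbb{U}}
\def\Hom{\mathrm{Hom}}\def\End{\mathrm{End}}\def\Ann{\mathrm{Ann}}
\def\ch{\mathrm{ch}}\def\sgn{\mathrm{sgn}}\def\re{\mathrm{Re}\,}
\def\pr{\mathrm{pr}}\def\tr{\mathrm{tr}}\def\Tr{\mathrm{Tr}}\def\ii{\mathrm{i}}

\title{Cycles of quantum Langlands kernels and rational vertex algebras}
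\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We attach a vertex operator algebra to every simply laced simple Lie algebra and every conjugacy class of trace at least three in $\mathrm{SL}_2(\Z)$. It arises by closing a chain of quantum geometric Langlands kernels into a cycle, and it is an infinite extension of a product of principal $\cW$-algebras at real quadratic irrational levels.

We prove that these algebras are $C_2$-cofinite and rational. This gives, in every type $ADE$, infinitely many modular fusion categories, with $S$-matrices involving every real quadratic field. Along the way we show that the positively shifted algebras of chiral differential operators are strongly finitely generated, with associated variety finite over the Hitchin correspondence.
\end{abstract}

\tableofcontents

\section*{Introduction}

We show that the kernel vertex algebras of the quantum geometric Langlands program can be glued into rational vertex operator algebras. The ingredients live at irrational levels and have continuous families of simple modules. When the gluing is performed along a cycle, a finite semisimple representation theory remains.

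Let $\g$ be a simply laced simple Lie algebra with rank $r$, Coxeter number $h$ and degrees $d_1,\dots,d_r$. Let $\Lambda$ be the set of dominant weights in the root lattice. For an irrational $t>0$, let $\cW_t$ be the principal $\cW$-algebra of level $1/t-h$ and let $T^t_{\lambda,\mu}$ be its Arakawa--Frenkel modules.

A \emph{cycle} is a sequence $\bb=(b_i)_{i\in\Z/m}$ of integers $b_i\geq2$, not all equal to $2$. Up to rotation, cycles classify the conjugacy classes of trace at least $3$ in $\mathrm{SL}_2(\Z)$, through the product of the matrices $\left(\begin{smallmatrix}b_i&-1\\1&0\end{smallmatrix}\right)$. The periodic continued fractions
\begin{equation}\label{eq:t}
t_i=b_i-\frac1{t_{i+1}},\qquad t_i>1,
\end{equation}
are quadratic irrationals, and $\varepsilon=t_1\cdots t_m$ is the larger eigenvalue of that product. Our main result is the following.

\begin{introtheorem}[Proposition \ref{prop:existence}, Theorems \ref{thm:lisse} and \ref{thm:rational}]\label{thm:A}
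For every $\g$ and every cycle $\bb$, the $\cW_{t_1}\otimes\dots\otimes\cW_{t_m}$-module
$$
\cS_\g(\bb)=\bigoplus_{\lambda_1,\dots,\lambda_m\in\Lambda}\ \bigotimes_{i\in\Z/m}T^{t_i}_{\lambda_i,\lambda_{i-1}}
$$
is a simple self-contragredient vertex operator algebra of CFT type, with central charge $rm-h\dim\g\cdot\sum_i(b_i-2)$. It is $C_2$-cofinite and rational. In particular its modules form a modular fusion category.
\end{introtheorem}

The unit $\varepsilon$ can be read off from the character.

\begin{introtheorem}[Proposition \ref{prop:character}]\label{thm:B}
As $y\to0^+$, the character of $\cS_\g(\bb)$ satisfies
$$
\ch(\ii y)\sim\frac{\varepsilon^{r/2}}{|P/Q|^{m/2}\prod_j(\varepsilon^{d_j}-1)}\,e^{\pi rm/12y}.
$$
The entries of its $S$-matrix generate a field containing $\Q(\varepsilon)$. For fixed $\g$ and $m=1$, every real quadratic field occurs as $\Q(\varepsilon)$.
\end{introtheorem}

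The finiteness in Theorem \ref{thm:A} comes from a property of a single kernel. For $n\geq1$ and irrational $\kappa,\kappa'$ with $1/\kappa+1/\kappa'=n$, consider the shifted algebra of chiral differential operators
$$
\cD[n]=\bigoplus_{\lambda\in\Lambda}V^\kappa_\lambda\otimes V^{\kappa'}_{\lambda^*},
$$
where $V^\kappa_\lambda$ is the Weyl module of level $\kappa-h$. Simon raises the question of its associated scheme in \S8.3 of \cite{Sim25}. We give a partial answer.

\begin{introtheorem}[Theorem \ref{thm:kernel}]\label{thm:C}
The vertex algebra $\cD[n]$ is strongly finitely generated. Its associated scheme is finite over $\g\times\g$, and its points lie over pairs $(x,x')$ such that $x/\kappa$ and $x'/\kappa'$ have conjugate semisimple parts.
\end{introtheorem}

Let us explain where $\cS_\g(\bb)$ comes from. The algebras $\cD[n]$ were proposed by Creutzig and Gaiotto \cite{CG20}, and constructed in classical types by Moriwaki \cite{Mor22}. Simon \cite{Sim25} proves in types $A$ and $D$ that they are unique and that they compose under convolution, that is, under semi-infinite cohomology. Together with the coset construction, this yields his version of the fundamental local equivalence in those types.

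We convolve the two ends of one kernel with each other. The diagonal cohomology of $\cD[n]\otimes L_1(\g)$ is defined when $\kappa+\kappa'+1=0$. This forces $\kappa$ to be a quadratic irrational, and the coset construction shows that the result is $\cS_\g(n+2)$ as a module. Longer chains give longer cycles. Theorem \ref{thm:C} now suggests Theorem \ref{thm:A}: if $x'=-x$, then $x$ is conjugate to a multiple of itself of a different size, so it is nilpotent. We use this picture only as motivation, and construct the algebras directly.

The closest earlier work concerns $\g=\mathfrak{sl}_2$ and $m=1$. Then $\cS_\g(n+2)$ extends the Virasoro algebra of central charge $1-6n$ by the fields of weights $h_{3,3},h_{5,5},\dots$. Such extensions were found, and predicted to be rational, in \cite{EFH92} and by Flohr \cite{Flo93}. Related modular data appear in the study of Haagerup--Izumi categories \cite{EG11} and of $S$-fold theories \cite{GK23}; see also \cite{DJX26} for recent work on Haagerup vertex algebras. We claim no priority in that case. Gluing vertex algebras along plumbing graphs is an idea of Feigin and Gukov \cite{FG20}. We are not aware of an earlier proof of $C_2$-cofiniteness or rationality for these algebras in higher rank.

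The main idea of the proof is that the fields of $\cS_\g(\bb)$ are fusion products of a field $T_{\lambda,0}$ and a field $T_{0,\lambda}$. The product is local, although the factors are not. Whatever happens to one factor must therefore be compensated by the other, while their natural scales differ.

In Section \ref{sec:scheme} we apply this to exponential growth. A point of the associated variety defines an irregular singularity, near which the two factors must grow at opposite rates. This proves $C_2$-cofiniteness and Theorem \ref{thm:C}. The abelian prototype is the argument of \cite{DLM97} for lattices, which is also used for tori in \cite{Sim25}.

In Section \ref{sec:L0} we apply it to monodromy, and deduce that $L_0$ acts semisimply on every module. In Section \ref{sec:rational} we combine this with McRae's rigidity theorem \cite{McR26} to obtain rationality. Besides published results, we use the three recent preprints \cite{Hua25}, \cite{CDN26} and \cite{McR26}. We do not classify the simple modules; Section \ref{sec:further} describes what we expect.

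\section{Conventions and notations}

\subsection{Lie algebras and quantum groups}

We normalize the invariant form by $(\alpha,\alpha)=2$ for roots, and use it to identify $\g$ and $\h$ with their duals. The symbols $W,Q,P,\rho$ have their usual meaning. We write $V_\lambda$ for the simple module of highest weight $\lambda$, $V_{\lambda^*}$ for its dual, and $c_\lambda=(\lambda,\lambda+2\rho)$. The semisimple part of $x\in\g$ is $x_s$. For $\lambda\in\Lambda$ set
$$
\chi_\lambda(a)=\sum_\mu\dim V_\lambda[\mu]\,e^{2\pi\ii(\mu,a)}.
$$
These functions form a basis of $\C[\mathsf T]^W$, where $\mathsf T=\h/P$.

For $t\in\C\setminus\Q$, let $\cC_t$ be the semisimple ribbon category of finite dimensional $U_q(\g)$-modules with weights in $Q$, where $q=e^{\pi\ii t}$. A loop coloured by $V_\lambda$ around $V_\nu$ acts by $\chi_\lambda(\pm t(\nu+\rho))$, the sign depending only on orientations.

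\begin{lemma}\label{lem:reverse}
If $t+t'\in\Z$, there is a braid-reversed equivalence $\cC_t\to\cC_{t'}$ sending $V_\lambda$ to $V_\lambda$, and another sending $V_\lambda$ to $V_{\lambda^*}$.
\end{lemma}
\begin{proof}
Inverting $q$ reverses the braiding, and a diagram automorphism exchanges $V_\lambda$ and $V_{\lambda^*}$. So it suffices to compare $q$ and $-q$, which we do by a cocycle twist as in \cite{Mor22}. Choose a bimultiplicative $e:Q\times Q\to\{\pm1\}$ with $e(\alpha,\alpha)=(-1)^{(\alpha,\alpha)/2}$. On the weight space $\mu$, multiply $E_j,F_j,K_j$ by $e(\alpha_j,\mu)$, $e(\mu,\alpha_j)$, $(-1)^{(\alpha_j,\mu)}$ respectively. Since $[k]_{-q}=(-1)^{k-1}[k]_q$, we obtain a $U_{-q}(\g)$-module. Multiplication by $e(\mu,\nu)$ on products of weight spaces is a tensor structure. It changes the factor $q^{(\mu,\nu)}$ of the braiding into $(-q)^{(\mu,\nu)}$.
\end{proof}

\subsection{Vertex algebras}

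Let $U$ be a vertex operator algebra of CFT type. Modules are grading-restricted generalized modules. We write $M_{[\Delta]}$ for a generalized eigenspace of $L_0$, and $\Delta(M)$ for the lowest weight of a simple module. Set $R_U=U/C_2(U)$ and $X_U=\mathrm{Spec}\,R_U$. We view a point $x\in X_U$ as a linear form on $U$, and define the fibre
$$
M_x=M/\mathrm{span}\{u_{(-1)}v-x(u)v\ :\ u\in U,\ v\in M\}.
$$
The operator $L_{-1}$ acts on $M_x$. At the origin we have $M_0=M/C_1(M)$. The modules with $\dim M_0<\infty$ form a braided tensor category, whose product $\boxtimes$ represents intertwining operators \cite{Hua25}.

Let $V^\kappa$ be the affine vertex algebra of level $\kappa-h$, with $\kappa\notin\Q$. The Weyl modules $V^\kappa_\lambda$, $\lambda\in\Lambda$, generate a braided category equivalent to $\cC_{1/\kappa}$ \cite{KL94}. We have $(V_\lambda^\kappa)_x=V_\lambda$, and $L_{-1}$ acts there as $x/\kappa$ by the Sugawara formula.

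\subsection{Principal $\cW$-algebras}

Let $t>0$ be irrational, so that $\cW_t=H_{DS}(V^{1/t})$. We use the following results.

\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} (\cite{Ara07}, \cite{ACL19}) The algebra $\cW_t$ is simple and freely generated, of central charge $c=r-h\dim\g\,(t+1/t-2)$. The Miura map into the level one Heisenberg algebra identifies both $R_{\cW_t}$ and the Zhu algebra with $\C[\h]^W$. The Verma module $M(\xi)$ has a PBW basis and lowest weight $\frac12(\xi,\xi)+\frac{c-r}{24}$. Feigin--Frenkel duality $\cW_t\simeq\cW_{1/t}$ acts by $\xi\mapsto-\xi$.

\item\label{W2} (\cite{AF19}) Let $T_{\lambda,\mu}=T^t_{\lambda,\mu}$ be the simple quotient of $M(\xi_{\lambda,\mu})$, where $\xi_{\lambda,\mu}=\sqrt t(\lambda+\rho)-(\mu+\rho)/\sqrt t$. Then $T_{\lambda,0}=H_{DS}(V_\lambda^{1/t})$, duality identifies $T^t_{\lambda,\mu}$ with $T^{1/t}_{\mu,\lambda}$, and
$$
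\ch\,T_{\lambda,\mu}=\eta(\tau)^{-r}\sum_{w\in W}\sgn(w)\,e^{\pi\ii\tau|\sqrt t(\lambda+\rho)-w(\mu+\rho)/\sqrt t|^2}.
$$

\item\label{W3} (\cite{ACL19}) If $t=\kappa/(\kappa+1)$ and $\mu\in\Lambda$, then $V^\kappa_\mu\otimes L_1(\g)=\bigoplus_{\lambda\in\Lambda}V_\lambda^{\kappa+1}\otimes T_{\lambda,\mu}$.

\item\label{W4} (\cite{CDN26}) The $T_{\lambda,0}$, $\lambda\in\Lambda$, generate a braided tensor category of $C_1$-cofinite modules equivalent to $\cC_t$.

\item\label{W5} (\cite{Ara15}) Reduction of Weyl modules commutes with passing to $C_2$-quotients. Thus $X_{\cW_t}$ is the Kostant slice, and taking symbols of cocycles identifies $(T_{\lambda,0})_x$ with $V_\lambda$.
\end{enumerate}

In \ref{W5}, $L_{-1}$ acts as $tx$. The symbol of the Miura map is the Chevalley restriction, so $tx_s$ is conjugate to $\pm\sqrt t\,\xi$, where $\xi$ is the coordinate of $x$ from \ref{W1}. By duality, $L_{-1}$ acts on $(T_{0,\lambda})_x\simeq V_\lambda$ through an element with semisimple part $\mp\xi/\sqrt t$. From \ref{W1} and \ref{W2} we get
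\begin{equation}\label{eq:weight}
\Delta(T_{\lambda,\mu})=\frac t2c_\lambda+\frac1{2t}c_\mu-(\lambda,\mu)-(\lambda+\mu,\rho).
\end{equation}

\section{Construction of the algebras}

\subsection{A braided category of $\cW_t$-modules}

\begin{proposition}
For $\lambda,\mu\in\Lambda$ we have $T_{\lambda,0}\boxtimes T_{0,\mu}\simeq T_{\lambda,\mu}$. These modules generate a braided category equivalent to $\cC_t\boxtimes\cC_{1/t}$.
\end{proposition}
\begin{proof}
Put $T=T_{\lambda,0}$, $T'=T_{0,\mu}$ and $M=T\boxtimes T'$. By \ref{W4} and duality, $M$ is rigid and $\End(M)=\Hom(T^*\boxtimes T,T'\boxtimes T'^*)=\C$.

The simple algebra $V^\kappa\otimes L_1(\g)$ acts on the module in \ref{W3}. Restrict this action to $(V_\lambda^{\kappa+1}\otimes T)\times(V^{\kappa+1}\otimes T')$. We get a nonzero intertwining operator from $T\times T'$ to $T_{\lambda,\mu}$. Hence $T_{\lambda,\mu}$ is $C_1$-cofinite \cite{Miy14} and is a quotient of $M$.

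Likewise $M^*$ surjects onto the contragredient $T_{\lambda^*,\mu^*}$ of $T_{\lambda,\mu}$. This gives a nonzero pairing $T_{\lambda,\mu}\boxtimes M^*\to\cW_t$, hence a nonzero map $T_{\lambda,\mu}\to M$. The composite $M\to T_{\lambda,\mu}\to M$ is nonzero, so it is an isomorphism.

By \eqref{eq:weight} and the balancing equation, the double braiding of $T$ and $T'$ is trivial. Thus $\boxtimes$ defines a braided functor on $\cC_t\boxtimes\cC_{1/t}$. It sends distinct simple objects to distinct simple modules, so it is fully faithful.
\end{proof}

\subsection{Gluing}

We treat two situations together.
\begin{enumerate}
\item[(S)] $U=\bigotimes_i\cW_{t_i}$, with $T^i_\lambda=T^{t_i}_{\lambda,0}$ and $T'^i_\lambda=T^{t_{i+1}}_{0,\lambda}$, tensored with the vacuum in the other factors.
\item[(D)] $U=V^\kappa\otimes V^{\kappa'}$ and $m=1$, with $T^1_\lambda=V^\kappa_\lambda\otimes V^{\kappa'}$ and $T'^1_\lambda=V^\kappa\otimes V^{\kappa'}_{\lambda^*}$.
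\end{enumerate}
These modules generate a semisimple braided category $\cM$, which is a Deligne product of $2m$ factors \cite{CKM22}. For $\bl\in\Lambda^m$ put
$$
A_{\bl}=\boxtimes_i\,(T^i_{\lambda_i}\boxtimes T'^i_{\lambda_i}),\qquad A=\bigoplus_{\bl}A_{\bl}.
$$
So $A$ is $\cS_\g(\bb)$ or $\cD[n]$. In case (D) we have $\Delta(A_\lambda)=nc_\lambda/2$. In case (S), equations \eqref{eq:t} and \eqref{eq:weight} give
\begin{equation}\label{eq:positive}
\Delta(A_{\bl})=\frac12\sum_i\Big((b_i-2)c_{\lambda_i}+|\lambda_i-\lambda_{i-1}|^2\Big).
\end{equation}
In both cases $\Delta(A_{\bl})$ is an integer, it is at least $2$ for $\bl\neq0$, and it is bounded below by a positive definite quadratic form in $\bl$.

\begin{proposition}\label{prop:existence}
The module $A$ is a simple vertex operator algebra of CFT type extending $U$. The component $A_{\bl}\boxtimes A_{\bmu}\to A_{\bnu}$ of its product is nonzero exactly when $V_{\nu_i}\subset V_{\lambda_i}\otimes V_{\mu_i}$ for all $i$. In case (S) it is self-contragredient.
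\end{proposition}
\begin{proof}
By Lemma \ref{lem:reverse}, the factors of $\cM$ are braid-reversed equivalent in pairs, and $A$ is the canonical algebra of these equivalences. The gluing theorem (\cite{CKM22}, and \cite{CMY22} for infinite sums) says that such an algebra with integral weights is a simple vertex algebra. Its product is a sum over dual bases of the spaces $\Hom(V_{\lambda_i}\otimes V_{\mu_i},V_{\nu_i})$, which gives the second claim. In case (S) we have $A_{[1]}=0$, so $A$ is self-contragredient \cite{Li94}. The central charge in Theorem \ref{thm:A} follows from \ref{W1} and \eqref{eq:t}.
\end{proof}

Fix $i$ and $\lambda$, and put $T=T^i_\lambda$ and $T'=T'^i_\lambda$. Let $\cE_T$ be a nonzero intertwining operator from $T\times T^*$ to $U$; it is unique up to a scalar. The product of $A$ gives a morphism
\begin{equation}\label{eq:f}
f:(T\boxtimes T')\boxtimes(T^*\boxtimes T'^*)\longrightarrow A.
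\end{equation}
We shall use two facts about it.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} On the summand $U\subset T'\boxtimes T'^*$, the morphism $f$ restricts to a nonzero multiple of $\cE_T$. The same holds with $T$ and $T'$ exchanged. Indeed, the restriction must land in $A_0=U$, and the component of $f$ in $U$ is a nonzero multiple of the product of the two evaluations.
\item\label{F2} All other summands of $T\boxtimes T^*$ and of $T'\boxtimes T'^*$ have irrational weights. So the summand $U$ is singled out by its exponents.
\end{enumerate}

\section{Correlation functions}\label{sec:corr}

Let $M_1,\dots,M_k$ be simple objects of $\cM$ and let $M_1\boxtimes\dots\boxtimes M_k\to A$ be a morphism. Composing intertwining operators gives a multivalued holomorphic function of distinct points $z_1,\dots,z_k$, with values in $\prod_dA_{[d]}$. We apply to it a linear map $\ell$ of one of two kinds, and call the result $\langle v_1,\dots,v_k\rangle$.
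\begin{enumerate}
\item[(I)] $\ell$ is a linear form with $\ell(u_{(-1)}a)=x(u)\ell(a)$ for all $u\in U$, where $x\in X_U$. Any point of $X_A$ is an example.
\item[(II)] $\ell(a)=\pr\circ Y_X(a,1)\in\End(X_{\leq\Delta})$. Here $X$ is an $A$-module, $X_{\leq\Delta}=\bigoplus_{j\geq0}X_{[\Delta-j]}$, and $\pr$ is the projection to $X_{\leq\Delta}$. We shift the coordinate, so that the $z_i$ are near $1$ and $X$ sits at $0$. If the morphism lands in $U$, then $X$ may be any $U$-module.
\end{enumerate}
Choose homogeneous bases of complements to $C_1(M_i)$. Let $F$ be the finite vector of correlation functions of these basis vectors. The next lemma follows the method of \cite{Hua05}.

\begin{lemma}\label{lem:ode}
\begin{enumerate}[label=(\alph*)]
\item Every correlation function is a linear combination of entries of $F$. In case (I) the coefficients are polynomials in the $(z_i-z_j)^{-1}$, whose constant terms compute the class in $\bigotimes(M_i)_x$. In case (II) they are regular functions of distinct nonzero $z_i$, times left and right multiplications by modes of $U$.
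\item Hence $F$ satisfies a first order linear system with such coefficients. In case (I) it has the form $\partial_{z_i}F=(L_i+O(\max_{j\neq l}|z_j-z_l|^{-1}))F$ for distant points, where $L_i$ is the transpose of $L_{-1}$ on $(M_i)_x$.
\item Let $\delta$ be a difference $z_i-z_j$, or the overall scale of the configuration. Multiply each entry of $F$ by $\delta^{d}$, where $d$ is its total weight above the lowest one. Then the equation in $\delta$ has a simple pole at $0$. The residue along $z_i=z_j$ depends neither on $\ell$ nor on the other points.
\item The series $F$ converges locally uniformly, for $z_i$ near $1$ in case (II). It continues analytically along every path of distinct points, nonzero in case (II).
\end{enumerate}
\end{lemma}
\begin{proof}
Let $u\in U$ have weight $d>0$. In case (I), apply the residue theorem to $Y(u,\zeta)/(\zeta-z_i)$:
$$
\langle\dots u_{(-1)}v_i\dots\rangle=x(u)\langle\dots v_i\dots\rangle-\sum_{j\neq i}\sum_{p\geq0}\frac{(-1)^p}{(z_j-z_i)^{p+1}}\langle\dots u_{(p)}v_j\dots\rangle.
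$$
In case (II), use $\zeta^{d-1}Y(u,\zeta)/(\zeta-z_i)$. The residues at $0$ and $\infty$ then involve only modes that can be composed with $\End(X_{\leq\Delta})$, on the right and on the left respectively. In both cases every term on the right has smaller total weight, and induction gives (a). Since $\partial_{z_i}$ acts as $L_{-1}$ on $v_i$, we get (b). Here we use that $\dim(M_i)_x$ is independent of $x$ for the modules $T,T'$ to which the formula for $L_i$ will be applied.

In each term the total weight drops by at least the order of the pole. Terms without a pole in $\delta$ therefore vanish at $\delta=0$ after rescaling. This gives (c).

As a series in the overall scale, $F$ is a formal solution of an equation with a simple pole, so it converges. The linear system provides the continuation.
\end{proof}

We record two consequences. First, expansions along a collision can be computed term by term, that is, with the tensor product of $\cM$.

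Second, by (c), every solution has an expansion in terms $\delta^a(\log\delta)^j$ along $\delta=z_i-z_j$, where $a$ lies in finitely many fixed classes modulo $\Z$ and $j$ is bounded. The coefficient of a given $\delta^a$ is therefore a fixed finite combination of integrals over a circle, applied to finitely many branches. We call this operation \emph{extraction}. It preserves holomorphic dependence on parameters, and two extractions along disjoint pairs of points commute.

\section{The associated scheme}\label{sec:scheme}

\subsection{Finiteness}

\begin{proposition}\label{prop:finite}
The ring $R_A$ is a finite $R_U$-module.
\end{proposition}
\begin{proof}
Let $G_p\subset A$ be spanned by the vectors $a^1_{(-n_1)}\cdots a^k_{(-n_k)}|0\rangle$ with $n_j\geq1$ and $\sum\mathrm{wt}\,a^j\leq p$. Then $(G_p)_{(j)}G_{p'}\subset G_{p+p'}$ for all $j\in\Z$, and $A_{[d]}\cap G_{d-1}\subset C_2(A)$; see \cite{Ara12}.

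Put $|\bl|=\sum(\lambda_i,\rho)$, and let $A_{<\bl}$ be the sum of the $A_{\bnu}$ with $|\bnu|<|\bl|$. Let $p(\bl)$ be the least $p$ such that
$$
A_{\bl}\subset C_1(A_{\bl})+A_{<\bl}+G_p,
$$
where $C_1$ refers to $U$. It is finite. We claim that $p(\bl+\bmu)\leq p(\bl)+p(\bmu)$.

Choose complements to $C_1$ in $A_{\bl}$ and $A_{\bmu}$ whose elements $a,a'$ have lifts
$$
\tilde a\in G_{p(\bl)}\cap(a+A_{<\bl}),\qquad\tilde a'\in G_{p(\bmu)}\cap(a'+A_{<\bmu}).
$$
The product of $A_{\bl}$ and $A_{\bmu}$ lies in $A_{\bl+\bmu}\oplus A_{<\bl+\bmu}$, and it projects onto the simple module $A_{\bl+\bmu}$ by Proposition \ref{prop:existence}. Lemma \ref{lem:ode}(a) with $x=0$ shows that the projections of the $a_{(j)}a'$ span $A_{\bl+\bmu}$ modulo $C_1$. Finally $a_{(j)}a'\equiv\tilde a_{(j)}\tilde a'$ modulo $A_{<\bl+\bmu}$. This proves the claim.

The monoid $\Lambda^m$ is finitely generated, so $p(\bl)$ grows at most linearly. The weight $\Delta(A_{\bl})$ grows quadratically. Thus, with finitely many exceptions, $A_{\bl}\subset C_1(A_{\bl})+A_{<\bl}+C_2(A)$. By induction on $|\bl|$ and on the weight, complements to $C_1$ in the exceptional summands generate $R_A$ over $R_U$.
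\end{proof}

\subsection{An irregular Knizhnik--Zamolodchikov equation}

We need a lower bound on the growth of one solution. It is a fragment of the relation between Stokes data and quantum groups (compare \cite{TL16}), but we need it for arbitrary $y\in\g$.

Call $y\in\g$ \emph{well placed} if no root takes a nonzero purely imaginary value on $y_s$. For any $y$, all but finitely many rotations $e^{\ii\vartheta}y$ are well placed. Let $\eta(y)$ be the dominant conjugate of $\re y_s$. We say that $\lambda\in\Lambda$ is \emph{adapted} to $y$ if it is orthogonal to every root orthogonal to $\eta(y)$.

\begin{lemma}\label{lem:KZ}
Let $\kappa\notin\Q$, let $y$ be well placed, and let $\lambda$ be adapted to $y$. Let $\iota\in V_\lambda\otimes V_\lambda^*$ be the canonical invariant and $\Omega$ the Casimir tensor. Let $E$ be the solution of
$$
\partial_zE=\Big(y^{(1)}+\frac{\Omega}{\kappa z}\Big)E,\qquad E=z^{-c_\lambda/\kappa}(\iota+O(z)).
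$$
Then $\|E(z)\|\geq z^{-C}e^{(\lambda,\eta(y))z}$ for some $C$ and all large real $z$.
\end{lemma}
\begin{proof}
Conjugate $y$ so that $y_s\in\h$ and $\re y_s$ is dominant. Let $\Ll$ be the common centralizer of $y_s$ and $\re y_s$. A highest weight vector $v\in V_\lambda$ spans an $\Ll$-stable line, and $yv=\sigma v$ with $\re\sigma=(\lambda,\eta(y))$. On the sum of the other weight spaces, all eigenvalues of $y$ have smaller real part.

Consider the flat system
$$
\partial_{z_i}\Psi=\Big(y^{(i)}+\sum_{j\neq i}\frac{\Omega_{ij}}{\kappa(z_i-z_j)}\Big)\Psi
$$
on $V_\lambda\otimes V_\lambda^*\otimes V_\lambda$. As $\kappa$ is irrational, it has a unique solution with leading term $(z_1-z_2)^{-c_\lambda/\kappa}\iota\otimes e^{\sigma z_3}v$ along $z_1=z_2$. Put $G(z,u)=e^{\sigma u}\Psi(z,0,-u)$ for $z,u>0$. The equation in $z$ shows that $G$ is holomorphic in $1/u$ near $0$, and that $G(z,\infty)=E(z)\otimes v$. Moreover $G$ has weight $\lambda$ for the centre of $\Ll$, and
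$$
\partial_uG=\Big(\sigma-y^{(3)}+\frac{\Omega_{23}}{\kappa u}+\frac{\Omega_{13}}{\kappa(u+z)}\Big)G.
$$

\emph{Upper bound.} Write $G=G_0+G_1$, where $G_0$ is the component along $v$ in the third factor. On that component, $\Omega_{j3}$ compresses to the element $\lambda\in\h$ acting on the $j$-th factor. This element is central in $\Ll$, so $(\lambda^{(1)}+\lambda^{(2)})G_0=0$. Hence, uniformly in $z>0$,
\begin{align*}
\partial_uG_0&=\frac{\lambda^{(2)}}\kappa\Big(\frac1u-\frac1{u+z}\Big)G_0+O(1/u)\,G_1,\\
\partial_uG_1&=(\sigma-y^{(3)})G_1+O(1/u)\,G.
\end{align*}
Let $g(u)=\sup_{u'\geq u}\|G(z,u')\|$, which is finite. The spectrum of $\sigma-y^{(3)}$ in the second equation has positive real part. Integrating from infinity gives $\|G_1(u)\|\leq Cg(u)/u$. The first equation then gives, for $u$ at least some $u_0$ independent of $z$,
$$
g(u)\leq C\|E(z)\|+C\int_u^\infty\Big(\frac1{u'}-\frac1{u'+z}+\frac1{u'^2}\Big)g(u')\,du'.
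$$
By Gronwall's lemma, $\|G(z,u_0)\|\leq C'(1+z)^{C'}\|E(z)\|$.

\emph{Lower bound.} The coefficient of $u^{-c_\lambda/\kappa}$ in the expansion of $G$ at $u=0$ has the form $\beta(z)\otimes\iota_{23}$. Since $\Omega_{12}+\Omega_{13}$ kills such vectors, $\partial_z\beta=y\beta$. When all three points are scaled to zero, the leading part of $\Psi$ solves the ordinary Knizhnik--Zamolodchikov equation. Thus $\beta(0)=dv$, where $d$ is the coefficient of the associator between the two vacuum channels of $V_\lambda\otimes V_\lambda^*\otimes V_\lambda$. The category is rigid \cite{KL94}, so $d\neq0$. Hence $\beta(z)=de^{\sigma z}v$.

For $z\geq2u_0$, the equation in $u$ is uniformly bounded on $|u|=u_0$. Extraction gives $\|\beta(z)\|\leq C\|G(z,u_0)\|$, and the lemma follows.
\end{proof}

\subsection{Comparing rates of growth}

Fix $\phi\in X_A$ with image $x\in X_U$, and fix $i$. Let $y\in\g$ be the element through which $L_{-1}$ acts on $(T^i_\lambda)_x\simeq V_\lambda$. Let $y'\in\g$ be such that $-L_{-1}$ has the same eigenvalues on $(T'^i_\lambda)_x$ as $y'$ has on $V_\lambda$. Neither depends on $\lambda$.

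In case (D), with $x=(x_1,x_2)$, we have $y=x_1/\kappa$ and $y'=x_2/\kappa'$. In case (S), with $x$ given by $(\xi_1,\dots,\xi_m)$, we have up to conjugation
\begin{equation}\label{eq:y}
y_s=\pm\sqrt{t_i}\,\xi_i,\qquad y'_s=\pm\xi_{i+1}/\sqrt{t_{i+1}}.
\end{equation}

\begin{proposition}\label{prop:growth}
If $y$ is well placed, then $|\eta(y)|^2\leq(\eta(y),\eta(y'))$.
\end{proposition}
\begin{proof}
Let $\lambda$ be adapted to $y$, and put $T=T^i_\lambda$ and $T'=T'^i_\lambda$. We compare two estimates for the functions $\phi(\cE_T(v,z)v^*)$, where $v\in T$ and $v^*\in T^*$.

\emph{Step 1: one of them grows at rate at least $(\lambda,\eta(y))$.} In case (D), these functions for $v,v^*$ of lowest weight are the entries of the solution $E$ of Lemma \ref{lem:KZ}. Transposition replaces $(\lambda,y)$ by $(\lambda^*,-y)$, which does not affect that lemma.

In case (S), write $T=H_{DS}(V^\kappa_\lambda)$ with $\kappa=1/t_i$. Extend the point of the Kostant slice by zero on the ghosts. This is a character of the $C_2$-algebra of the Drinfeld--Sokolov complex, which kills coboundaries and induces $x$. Tensor the affine operator $\cE$ with the vertex operator of the ghosts, and evaluate on cocycles $v,v^*$. The reduction in the proof of Lemma \ref{lem:ode} gives
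$$
E(z)(\bar v,\bar v^*)+O(\|E(z)\|/z),
$$
where the symbols $\bar v,\bar v^*$ span $V_\lambda,V_{\lambda^*}$ by \ref{W5}. So the operator induced in cohomology is a nonzero multiple of $\cE_T$, and Lemma \ref{lem:KZ} applies again.

\emph{Step 2: the fused field is bounded.} Consider the vector $F(z,z')$ for the morphism \eqref{eq:f}, with $T$ at $z$, $T'$ at $z'$, and $T^*\boxtimes T'^*$ at $0$. It has a Laurent expansion in $\delta=z-z'$, with a pole of bounded order. Each coefficient has the form $\phi(Y(a,z')a')$ with $a,a'\in A$. Since $\phi$ kills $C_2(A)$, this is a polynomial in $1/z'$, so it is bounded for $z'\geq3$.

After the rescaling in Lemma \ref{lem:ode}(c), we have $\delta\partial_\delta F=C(\delta,z')F$, where $C$ is holomorphic and uniformly bounded for $|\delta|\leq2$ and $z'\geq3$. The recursion for the Laurent coefficients then bounds $F$ at $\delta=1$ by a fixed finite number of them. Hence $F(z,z-1)$ is bounded for real $z\geq4$.

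\emph{Step 3: moving $T'$.} Move $z'$ along the real axis from $z-1$ to $1$. By Lemma \ref{lem:ode}(b),
$$
\partial_{z'}F=\Big(L'+O\Big(\frac1{z'}+\frac1{z-z'}\Big)\Big)F,
$$
and the largest real part of an eigenvalue of $-L'$ is $(\lambda,\eta(y'))$. Gronwall's lemma gives, for every $\epsilon>0$,
$$
\|F(z,1)\|\leq C_\epsilon\,e^{((\lambda,\eta(y'))+\epsilon)z}.
$$

\emph{Step 4: fusing $T'$ with $T'^*$.} By \ref{F1} and \ref{F2}, each $\phi(\cE_T(v,z)v^*)$ is a finite combination of coefficients of three-point functions at $z'=0$. The system is uniformly bounded on $|z'|=1$ for $z\geq2$. So extraction shows that $\phi(\cE_T(v,z)v^*)=O(\|F(z,1)\|)$.

Comparing with Step 1, we get $(\lambda,\eta(y))\leq(\lambda,\eta(y'))$. The ray through $\eta(y)$ is a limit of rays through adapted weights, which finishes the proof.
\end{proof}

\begin{theorem}\label{thm:lisse}
The vertex algebra $\cS_\g(\bb)$ is $C_2$-cofinite.
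\end{theorem}
\begin{proof}
Let $\phi\in X_A$ lie over $(\xi_i)$. Since $X_A$ is conic, we may assume that every $\xi_i$ is well placed. Proposition \ref{prop:growth}, the Cauchy--Schwarz inequality and \eqref{eq:y} give
$$
\sqrt{t_it_{i+1}}\;|\re\xi_i|\leq|\re\xi_{i+1}|.
$$
Going once around the cycle, we find $\varepsilon|\re\xi_i|\leq|\re\xi_i|$. So $\re\xi_i=0$, and hence $\xi_i=0$ as it is well placed. Thus $X_A$ lies over the origin of $X_U$. By Proposition \ref{prop:finite}, $R_A$ is finite dimensional.
\end{proof}

\begin{theorem}\label{thm:kernel}
Theorem \ref{thm:C} holds.
\end{theorem}
\begin{proof}
The finiteness statements follow from Proposition \ref{prop:finite}. In case (D) the roles of $T$ and $T'$ can be exchanged. If $y$ and $y'$ are both well placed, adding the two inequalities of Proposition \ref{prop:growth} gives $\eta(y)=\eta(y')$.

So for all but finitely many $\vartheta$, some $w\in W$ maps $\re(e^{\ii\vartheta}y_s)$ to $\re(e^{\ii\vartheta}y'_s)$. One $w$ works for two values of $\vartheta$ that differ modulo $\pi$, and then $wy_s=y'_s$.
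\end{proof}

\section{Semisimplicity of $L_0$}\label{sec:L0}

From now on we are in case (S).

\subsection{Approximation by Verma modules}

Let $\UU=\bigoplus\UU_k$ be the free algebra on the modes of $U$, where $\UU_k$ raises the weight by $k$. A \emph{thickened Verma module} is a finite direct sum of modules $M(\xi)$, where $\xi$ is the tautological point of a finite subscheme of $\h^m$. The next lemma lets us check identities on such modules.

\begin{lemma}\label{lem:density}
Let $X$ be a $U$-module and $\Delta\in\C$. There is a thickened Verma module $M$ such that every element of $\UU_0$ killing $M_{[\Delta]}$ kills $X_{[\Delta]}$.
\end{lemma}
\begin{proof}
We only consider weights in $\Delta+\Z$. Say that a module has depth at most $k$ if it has no weights below $\Delta-k$. We argue by induction on $k$, the case $k=-1$ being trivial.

Let $X$ have depth at most $k$, and let $J=\UU_k\UU_{-k}$, an ideal of $\UU_0$. Let $R=\C[\h^m]^{W^m}$ be the Zhu algebra of $U$. By the PBW property of Verma modules and their contragredients, each $j\in J$ acts on the weight space $\Delta$ of every module of depth at most $k$ as
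$$
\sum_{I,K}u_{-I}\,r_{IK}\,u_K.
$$
Here $u_{-I}$ and $u_K$ run over the PBW monomials of degree $k$, and the $r_{IK}\in R$ act in weight $\Delta-k$ and depend only on $j$. On level $k$ of a Verma module, $j$ has matrix $r\Sigma$, where $\Sigma$ is the Shapovalov matrix. We have $\det\Sigma\neq0$, because by \ref{W2} the map $M(\xi_{\nu,\nu'})\to T_{\nu,\nu'}$ is bijective up to level $k$ when $\nu,\nu'$ are far from the walls.

Let $\mathfrak m\subset R$ be the ideal of the finite support of $X_{[\Delta-k]}$. Let $M'$ be the Verma module over $\C[\h^m]/\mathfrak m^N\C[\h^m]$. If $j\in J$ kills $M'_{[\Delta]}$, then $r\det\Sigma\equiv0$ modulo $\mathfrak m^N$. For $N$ large, the Artin--Rees lemma then puts the entries of $r$ in the annihilator of $X_{[\Delta-k]}$. Thus
\begin{equation}\label{eq:J}
J\cap\Ann M'_{[\Delta]}\subset\Ann X_{[\Delta]}.
\end{equation}

Let $\mathfrak a=\Ann(X\oplus M')_{[\Delta]}$. The module $\UU_0/\mathfrak a$ embeds in the weight space $\Delta$ of a power of $X\oplus M'$. Take the submodule it generates, and divide by the submodule generated in weight $\Delta-k$. The result has depth at most $k-1$, and its weight space $\Delta$ is $\UU_0/(\mathfrak a+J)$. By induction there is a thickened Verma module $M''$ with $\Ann M''_{[\Delta]}\subset\mathfrak a+J$.

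Take $M=M'\oplus M''$. An element killing $M_{[\Delta]}$ has the form $a+j$ with $a\in\mathfrak a$ and $j\in J$. Then $j$ kills $M'_{[\Delta]}$. By \eqref{eq:J}, $a+j$ kills $X_{[\Delta]}$.
\end{proof}

We obtain a surjection from the image of $\UU_0$ in $\End\,M_{[\Delta]}$ to its image in $\End\,X_{[\Delta]}$. We call it the \emph{specialization}.

\subsection{Monodromy operators}

Let $T$ be one of the $T^i_\lambda$ or $T'^i_\lambda$. Choose lowest weight vectors $v,v^*$ with $\cE_T(v,z)v^*=z^{-2\Delta(T)}(|0\rangle+O(z))$. For a $U$-module $X$, let $F_T(z_1,z_2)$ be the $\End(X_{[\Delta]})$-block of
$$
Y_X(\cE_T(v,z_1-z_2)v^*,z_2).
$$
Continue it as $z_1$ goes once around $0$, positively or negatively, without encircling $z_2$. Then extract the coefficient of $(z_1-z_2)^{-2\Delta(T)}$, and call it $\Phi^\pm_T$. All of these functions take values in the image of $\UU_0$, and they are compatible with specialization.

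\begin{lemma}\label{lem:hopf}
On a thickened Verma module, $\Phi^\pm_T$ is independent of $z_2$. For $T=T^i_\lambda$ and $T=T'^i_\lambda$ it is respectively
$$
\frac{\chi_\lambda(\pm\sqrt{t_i}\,\xi_i)}{\chi_\lambda(t_i\rho)}\qquad\text{and}\qquad\frac{\chi_\lambda(\mp\xi_{i+1}/\sqrt{t_{i+1}})}{\chi_\lambda(t_i\rho)},
$$
up to a choice of orientation independent of $\lambda$.
\end{lemma}
\begin{proof}
If $X$ is a simple object of $\cM$, then $\Phi_T^\pm$ is the loop coloured by $T$ around $X$, divided by $\dim T$. We have $\sqrt t\,\xi_{\nu,\nu'}\equiv t(\nu+\rho)$ and $\xi_{\nu,\nu'}/\sqrt t\equiv-(\nu'+\rho)/t$ modulo $P$. Also $\chi_\lambda(\rho/t_{i+1})=\chi_\lambda(t_i\rho)$ by \eqref{eq:t}. So the formulas hold for these modules.

Fix a level $k$, and identify the level $k$ subspaces of all $M(\xi)$ using the PBW basis. The system of Lemma \ref{lem:ode} depends polynomially on $\xi$. Hence $\Phi_T^\pm$ is a matrix depending holomorphically on $\xi\in\h^m$.

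When the weights $\nu_j,\nu'_j\in\Lambda$ are far from the walls, the Verma module agrees with $\bigotimes T_{\nu_j,\nu_j'}$ up to level $k$, so the formulas hold. As each $t_j$ is a positive irrational, the corresponding points $\xi$ are dense in the real form of $\h^m$. The formulas therefore hold for all $\xi$, and so on all thickenings.
\end{proof}

\begin{lemma}\label{lem:local}
Let $X$ be an $A$-module, $T=T^i_\lambda$ and $T'=T'^i_\lambda$. Then $\Phi^+_T=\Phi^-_{T'}$ on $X_{[\Delta]}$, for a suitable orientation independent of $\lambda$.
\end{lemma}
\begin{proof}
Let $\Psi(z_1,z_1',z_2,z_2')$ be the $\End(X_{[\Delta]})$-valued correlation function of \eqref{eq:f} on the chosen lowest weight vectors. Place the four points at the corners of a small rectangle near $1$. Put $z_1,z_2$ on the top edge, $z'_1,z'_2$ on the bottom edge, and $z_1,z_1'$ on the left.

Let $\gamma$ and $\gamma'$ be the loops in which $z_1$ and $z_1'$ respectively travel straight to $0$, circle it, and return. Their product, in a suitable order, is the loop in which the whole left edge is translated around $0$.

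Expand $\Psi$ in $z_1-z_1'$ and $z_2-z_2'$. The coefficients are two-point functions of fields of $A$ on $X$, so they are rational. Thus $\Psi$ is invariant under the product of the two loops. Its continuation along one of them therefore equals its continuation along the inverse of the other, say $\gamma\Psi=\gamma'^{-1}\Psi$.

Let $\pi$ and $\pi'$ extract the coefficients of $(z_1-z_2)^{-2\Delta(T)}$ and $(z'_1-z'_2)^{-2\Delta(T')}$. By \ref{F1} and \ref{F2}, we have $\pi'\Psi=CF_T$ and $\pi\Psi=CF_{T'}$, where $C=\pi\pi'\Psi$ is a nonzero constant. The loop $\gamma$ avoids the bottom edge, so it commutes with $\pi'$. Likewise $\gamma'$ commutes with $\pi$. Applying $\pi\pi'=\pi'\pi$ to $\gamma\Psi=\gamma'^{-1}\Psi$ gives $C\Phi^+_T=C\Phi^-_{T'}$.
\end{proof}

\subsection{Expressing $L_0$ through monodromy}

\begin{theorem}\label{thm:L0}
The operator $L_0$ acts semisimply on every $\cS_\g(\bb)$-module.
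\end{theorem}
\begin{proof}
Fix a module $X$ and a weight $\Delta$, and choose $M$ as in Lemma \ref{lem:density}. For $p\in\C[\mathsf T]^W$, define operators on $M_{[\Delta]}$ by
$$
\alpha_i(p)=p(\sqrt{t_i}\,\xi_i),\qquad\beta_i(p)=p(\xi_i/\sqrt{t_i}).
$$
By Lemma \ref{lem:hopf} they lie in the image of $\UU_0$. By Lemma \ref{lem:local}, if $p$ is even, then $\alpha_i(p)$ and $\beta_{i+1}(p)$ have the same specialization. It is therefore enough to find even functions $p_i$ such that, on $M_{[\Delta]}$,
\begin{equation}\label{eq:telescope}
L_0-\Delta=\sum_i\big(\alpha_i(p_i)-\beta_i(p_{i-1})\big).
\end{equation}

Since $\varepsilon^2\neq1$, the cyclic system
$$
t_ig_i-g_{i-1}/t_i=1
$$
has a solution $(g_i)$. Let $K=\Q(\varepsilon)$, which equals $\Q(t_i)$ for all $i$, and choose a $K$-linear complement $K'$ to $K$ in $\C$. Define a $\Q$-linear map $\varpi_i:\C\to\C$ by $\varpi_i(1)=0$, $\varpi_i(t_i)=1$, and $\varpi_i(a)=g_ia$ for $a\in K'$. Then
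\begin{equation}\label{eq:varpi}
t_i\varpi_i(t_ia)-\varpi_{i-1}(a)=t_ia\qquad\text{for all }a\in\C.
\end{equation}
On $K'$ this is the equation for the $g_i$. On $K$ it is checked for $a=1$ and for $a=1/t_i=b_{i-1}-t_{i-1}$.

Extend $\varpi_i$ to $\h=P\otimes\C$. At every $a\in\h$ define the germ
$$
a+x\longmapsto(\varpi_i(a),x)+\tfrac12g_i(x,x).
$$
This collection of germs is invariant under $P$, $W$ and $-1$. By interpolation and averaging, there is an even $p_i\in\C[\mathsf T]^W$ that agrees with these germs to any given order at any given finite set of points.

A local summand of $M$ has highest weight $\xi+\epsilon$, with $\xi\in\h^m$ and $\epsilon$ nilpotent. By \eqref{eq:varpi} and the equation for the $g_i$, we can choose the $p_i$ so that on every such summand
$$
p_i\big(\sqrt{t_i}(\xi_i+\epsilon_i)\big)-p_{i-1}\big((\xi_i+\epsilon_i)/\sqrt{t_i}\big)=(\xi_i,\epsilon_i)+\tfrac12(\epsilon_i,\epsilon_i).
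$$
By \ref{W1}, the sum of the right-hand sides is the nilpotent part of $L_0$. This is \eqref{eq:telescope}.
\end{proof}

\section{Proof of rationality}\label{sec:rational}

\subsection{A criterion for semisimplicity}

By a modular category we mean a finite ribbon category over $\C$ with nondegenerate braiding, not necessarily semisimple. The following lemma is a categorical form of a question of Etingof and Gelaki \cite{EG99}. It is only a tool here, and we make no claim of novelty for it.

\begin{lemma}\label{lem:criterion}
A modular category whose twist $\theta$ is diagonalizable on every object is semisimple.
\end{lemma}
\begin{proof}
Let $\cL=\int^XX^*\otimes X$ be the coend, with integral $\mathsf\Lambda$. Put $CF=\Hom(\one,\cL)$ and $Z=\End(\mathrm{id})$. The commutative algebra $Z$ acts on $\cL$, and hence on $CF$.

An endomorphism $g$ of an object has a trace $\Tr(g)\in CF$, and we set $\ch X=\Tr(\mathrm{id}_X)$. This trace is cyclic, so it vanishes on nilpotent endomorphisms. Let $K\subset CF$ be the span of all $\ch X$, and $H$ the span of those with $X$ projective. We use three known facts.
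\begin{enumerate}[label=(\roman*)]
\item $K$ is a subalgebra with basis the characters of simple objects, and $K=CF$ if and only if the category is semisimple \cite{Shi17}.
\item The Drinfeld map $D:CF\to Z$ is an algebra isomorphism, $Z\mathsf\Lambda=CF$, and $D(\theta\mathsf\Lambda)$ is a nonzero multiple of $\theta^{-1}$ (\cite{Lyu95}, \cite{Shi19}). The last statement is the relation $(ST)^3\propto S^2$, where $S(f)=D(f)\mathsf\Lambda$.
\item $S(H)=H$ \cite{GR20}.
\end{enumerate}

We claim that every $f\in CF$ acts on $H$ like some $\bar f\in K$. Let $R$ be projective. The functor $\Hom(R,-\otimes R)$ is exact, so
$$
\Hom(R,\cL\otimes R)=\int^X\End(X\otimes R).
$$
Let $g\in\End(X\otimes R)$ represent $f\otimes\mathrm{id}_R$. By the definition of the product of $\cL$, we have $f\cdot\ch R=\Tr(g)$. Since $X\otimes R$ is projective,
$$
\Tr(g)=\sum_Y\tr\big(g\,|\,\Hom(X\otimes R,Y)\big)\,\ch P_Y,
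$$
where $Y$ runs over the simple objects and $P_Y$ is the projective cover.

Put $\nu_f(R)=\tr(g\,|\,\Hom(X\otimes R,\one))$. It is well defined by cyclicity, and additive in $R$. As $g\otimes\mathrm{id}$ represents $f\otimes\mathrm{id}_{R\otimes Y^*}$, we obtain
$$
f\cdot\ch R=\sum_Y\nu_f(R\otimes Y^*)\,\ch P_Y.
$$
For $V$ simple, $\nu_{\ch V}(R)=\dim\Hom(V\otimes R,\one)$ is the multiplicity of $P_{V^*}$ in $R$. These functions span all additive functions of $R$. So $\nu_f=\nu_{\bar f}$ for some $\bar f\in K$, which proves the claim.

Now $z=D(f-\bar f)$ kills $D(H)$, so by (iii) it kills $H$. On an indecomposable projective $R$, the element $z$ is a scalar plus a nilpotent, and it multiplies $\ch R\neq0$ by that scalar. Hence $z$ is nilpotent.

Apply this to $f=D^{-1}(\theta^{-1})$. As $\theta^{-1}$ is semisimple, it is the semisimple part of $D(\bar f)$, and so a polynomial in $D(\bar f)$. By (ii), $\theta\mathsf\Lambda\in K$. The action of $Z$ preserves $K$, so $CF=Z\theta\mathsf\Lambda\subset K$. We conclude by (i).
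\end{proof}

\begin{theorem}\label{thm:rational}
The vertex algebra $\cS_\g(\bb)$ is rational, and its modules form a modular fusion category.
\end{theorem}
\begin{proof}
Theorem 1.3 of \cite{McR26} states that the modules of a simple, $\Z_{\geq0}$-graded, self-contragredient, $C_2$-cofinite vertex operator algebra form a modular category. It applies by Proposition \ref{prop:existence} and Theorem \ref{thm:lisse}. The twist $e^{2\pi\ii L_0}$ is diagonalizable by Theorem \ref{thm:L0}. So the category is semisimple by Lemma \ref{lem:criterion}.

By $C_2$-cofiniteness, every finitely generated weak module belongs to this category \cite{Miy04}. Hence every weak module is a direct sum of simple modules.
\end{proof}

\subsection{The vacuum character}

For $w\in W$, define a positive definite quadratic form on $\h_{\mathbb R}^m$ by
$$
B_w(\bmu)=\sum_{i=1}^mb_i|\mu_i|^2-2\sum_{i=1}^{m-1}(\mu_i,\mu_{i+1})-2(\mu_m,w\mu_1).
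$$

\begin{proposition}\label{prop:character}
The character of $\cS_\g(\bb)$ is
$$
\frac1{|W|\,\eta(\tau)^{rm}}\sum_{w\in W}\sgn(w)\sum_{\bmu\in(\rho+Q)^m}e^{\pi\ii\tau B_w(\bmu)},
$$
and Theorem \ref{thm:B} holds.
\end{proposition}
\begin{proof}
Insert \ref{W2} with $\mu_i=\lambda_i+\rho$. The product of the $m$ alternating sums is $W$-invariant in each $\mu_i$, and vanishes when some $\mu_i$ is singular. So we may sum over $(\rho+Q)^m$ and divide by $|W|^m$. A change of variables then removes all Weyl group elements but one.

On an eigenline of $w$ with eigenvalue $\zeta$, the form $B_w$ is a periodic Jacobi matrix of determinant $\varepsilon+\varepsilon^{-1}-\zeta-\zeta^{-1}$. Its discriminant on $Q^m$ is therefore $|P/Q|^m\varepsilon^{-r}\det(\varepsilon-w)^2$. The asymptotic formula follows from Poisson summation and Molien's identity
$$
\frac1{|W|}\sum_w\frac{\sgn(w)}{\det(\varepsilon-w)}=\prod_j\frac1{\varepsilon^{d_j}-1}.
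$$

Let $a$ be the constant in that formula. By modular invariance \cite{Zhu96}, $a$ is an integral combination of entries of the $S$-matrix. The number $a^2$ lies in $\Q(\varepsilon)$, and its Galois conjugate is $\varepsilon^{\dim\g-r}a^2\neq a^2$. So it generates $\Q(\varepsilon)$. Finally, every real quadratic field has a unit $\varepsilon>1$ of norm one, and this unit arises from $m=1$ and $b_1=\varepsilon+\varepsilon^{-1}$.
\end{proof}

\section{Further perspectives}\label{sec:further}

Nothing in this section is proved here.

\subsection{The simple modules}

Proposition \ref{prop:character} resembles the expression of the trivial character of a finite reductive group as an average of Deligne--Lusztig characters. The hyperbolic matrix plays the role of Frobenius, and $\varepsilon$ that of the cardinality of the field. We expect the simple modules to admit a Lusztig parametrization, and the Frobenius--Perron dimension of the category to be
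$$
|P/Q|^m\,\varepsilon^{-r}\prod_j(\varepsilon^{d_j}-1)^2.
$$
This formula would follow if there were a unique simple module of minimal weight, with a one-dimensional top space.

\subsection{Other cycles}

The diagonal reduction of $\cD[n]\otimes B$ makes sense for any strongly rational $B$ containing an affine algebra of positive level, and analogues exist for non-simply laced $\g$. We expect all of these algebras to be rational. Our proof would need a substitute for \ref{W1}--\ref{W5} for the relevant cosets.

\subsection{The associated schemes of the kernels}

We expect the map in Theorem \ref{thm:C} to be a bijection onto the Hitchin correspondence. Its scheme structure, and the case of negative shifts, remain to be determined.

\end{document}
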